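# The Eilenberg–Ganea problem for topological complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The category of an aspherical space is the height of a canonical class in the cohomology of its fundamental group. Farber asked for an algebraic description of the topological complexity of such a space. We show that the cohomological analogue of the Eilenberg–Ganea theorem fails by the largest possible factor: there are closed aspherical $n$-manifolds with topological complexity at least $(2-\varepsilon)n$ whose canonical class has height at most $(1+\varepsilon)n$. We then show that the analogue holds for every countable group once $\mathbb Z$ is replaced by the sphere spectrum. No fixed Postnikov truncation of the sphere spectrum suffices. We also prove that tori are the only finite aspherical complexes, up to homotopy, whose topological complexity equals their category.

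## 1. Introduction

The topological complexity $\mathrm{TC}(X)$ is the least $k$ such that $X\times X$ is covered by $k+1$ open sets over which the path fibration $X^I\to X\times X$ has sections. We normalize $\mathrm{cat}$ in the same way, and write $\mathrm{TC}(\pi)=\mathrm{TC}(K(\pi,1))$.

By theorems of Eilenberg–Ganea [EG], Stallings and Swan, $\mathrm{cat}\,K(\pi,1)=\mathrm{cd}\,\pi$. This number is also the height of the Berstein class [DR]. In 2006 Farber [Fa] asked for an algebraic description of $\mathrm{TC}(\pi)$. See [EM, JK] for recent accounts of this problem.

There is a natural candidate. Let $G=\pi\times\pi$ act on the set $\pi$ by $(g,h)a=gah^{-1}$. The extension $0\to I\to\mathbb Z[\pi]\to\mathbb Z\to0$ defines the *canonical class* $v\in H^1(G;I)$ of Costa and Farber. Put
$$h_{\mathbb Z}(\pi)=\sup\{k: v^k\neq0\text{ in }H^k(G;I^{\otimes k})\}.$$
Then
$$\mathrm{cd}\,\pi\le h_{\mathbb Z}(\pi)\le \mathrm{TC}(\pi)\le2\,\mathrm{cd}\,\pi. \tag{1}$$
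The direct analogue of the Eilenberg–Ganea theorem would be the equality $\mathrm{TC}=h_{\mathbb Z}$.

### Previous results

- Costa and Farber [CF] proved that if $K(\pi,1)$ is a complex of dimension $n\ge2$, then $\mathrm{TC}(\pi)=2n$ if and only if $h_{\mathbb Z}(\pi)=2n$. Topological complexity is maximal for the Klein bottle [CV] and for noncyclic torsion-free hyperbolic groups [D2].
- General lower bounds come from zero-divisors, weights [FG], pairs of subgroups [GLO2], essential classes [FM] and Bredon cohomology [FGLO]. All are at most $h_{\mathbb Z}$ (Remark 2.3).
- Farber, Grant, Lupton and Oprea [FGLO] characterized $\mathrm{TC}(\pi)$ by the existence of an equivariant map, and bounded it above using a Bredon cohomological dimension. Grant, Li, Meir and Patchkoria [GLMP] showed that relative cohomological dimensions of $\pi\times\pi$ with respect to the diagonal do not give $\mathrm{TC}(\pi)$ in general.

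To my knowledge, no group with $\mathrm{TC}(\pi)\neq h_{\mathbb Z}(\pi)$ was known.

### New results

The canonical class makes sense over any commutative ring spectrum $R$. Let $I_R$ be the fibre of the augmentation $R[\pi]\to R$ in $R[G]$-modules, and let $v_R\colon R\to\Sigma I_R$ be the connecting map. Define
$$h_R(\pi)=\sup\{k: v_R^{\otimes k}\colon R\to(\Sigma I_R)^{\otimes k}\text{ is nonzero}\}.$$
Write $\mathbb S$ for the sphere spectrum and $\mathbb S_t=\tau_{\le t}\mathbb S$ for its Postnikov truncations. Thus $\mathbb S_0=\mathbb Z$.

**Theorem A.** *For every $\varepsilon>0$ and $t\ge0$ there is a closed aspherical manifold of dimension $n>0$ whose fundamental group satisfies*
$$h_{\mathbb Z}(\pi)\le h_{\mathbb S_t}(\pi)\le(1+\varepsilon)n,\qquad \mathrm{TC}(\pi)\ge(2-\varepsilon)n .$$

By (1), the ratio $2$ cannot be exceeded. For these manifolds, all the lower bounds listed above are close to the trivial lower bound, while the true value is close to the trivial upper bound.

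**Theorem B.** *For every countable group $\pi$, we have $\mathrm{TC}(\pi)=h_{\mathbb S}(\pi)$.*

So $\mathrm{TC}(\pi)$ is the height of the canonical class over the spherical group ring. Farber's question does not specify what counts as algebraic, and Theorem A does not exclude every conceivable formula. Together, the two theorems settle the question in its Eilenberg–Ganea form.

When $h_{\mathbb S}(\pi)>\mathrm{cd}\,\pi$, Theorem B follows from the standard fibrewise Freudenthal argument [CJ, KW]. The remaining case can lie outside the stable range. It is handled by the next theorem, in which $\mathrm{hd}$ denotes homological dimension.

**Theorem C.** *If $h_{\mathbb Z}(\pi)=\mathrm{hd}\,\pi=n<\infty$, then $\pi\cong\mathbb Z^n$. In particular, a finite aspherical complex $X$ with $\mathrm{TC}(X)=\mathrm{cat}(X)$ is homotopy equivalent to a torus.*

The case $\mathrm{TC}(X)=1$ is due to Grant, Lupton and Oprea [GLO1].

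**Corollary D.**

1. *$\mathrm{TC}(\pi\times\mathbb Z)=\mathrm{TC}(\pi)+1$ for every countable group $\pi$.*
2. *The Iwase–Sakai conjecture [IS], that topological complexity equals monoidal topological complexity, holds for all finite aspherical complexes.*

### The examples

The manifolds in Theorem A are flat torus bundles with structure group $\{\pm1\}^d$. Colman and Grant [CG] bounded the topological complexity of a bundle using the equivariant topological complexity of its fibre. They observed that their bound says nothing about the Klein bottle, because a reflection of the circle has disconnected fixed set.

We exploit this situation. The components of the relevant isometry group form the vertices of a $d$-cube. Each step down the skeleta of this cube saves about $r$ motion planning rules, where $r$ is a parameter that we can make arbitrarily large. We choose a base over which homology permits descent to the $6$-skeleton, while $K$-theory forbids even descent to the boundary.

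## 2. Split actions

Spaces are compactly generated. For a discrete group $G$, an $R[G]$-module is an object of the stable $\infty$-category $\mathrm{Fun}(BG,\mathrm{Mod}_R)$. Equivalences are detected on underlying spectra. Tensor products are over $R$, with the diagonal action. For $R=\mathbb Z$ this is the derived category of $\mathbb ZG$.

For a $G$-space $Z$, put $R[Z]=R\wedge Z_+$. Call $Z$ **$R$-split** if the augmentation $R[Z]\to R$ has a section in $R[G]$-modules. The following properties are immediate.

- **(S1)** If $Z\to Z'$ is a $G$-map and $Z$ is split, then so is $Z'$. The converse holds if the map is a nonequivariant homotopy equivalence.
- **(S2)** Being split is preserved by restriction along group homomorphisms and by extension of scalars.
- **(S3)** The product of a split $G$-space and a split $G'$-space is a split $(G\times G')$-space.
- **(S4)** Let $\Omega_1^\infty R[Z]$ be the homotopy fibre of $\Omega^\infty R[Z]\to\Omega^\infty R$ over $1$. Then $Z$ is split if and only if the associated fibration over $BG$ with fibre $\Omega^\infty_1R[Z]$ has a section.

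There is a natural equivariant map $Z\to\Omega_1^\infty R[Z]$.

From now on $G=\pi\times\pi$. Let $J_k$ be the $(k+1)$-fold join of the $G$-set $\pi$. It is a $k$-dimensional, $(k-1)$-connected simplicial complex. We write its points as $\sum t_ia_i$. The stabilizer of such a point is the intersection of the stabilizers of those $a_i$ with $t_i>0$.

We use the following form of Schwarz's join criterion. See [FGLO], and [JK] for arbitrary groups.
$$\mathrm{TC}(\pi)\le k\iff\text{there is a $G$-map }EG\to J_k. \tag{2}$$

**Lemma 2.1.** *We have $h_R(\pi)\le k$ if and only if $J_k$ is $R$-split. Consequently*
$$\mathrm{cd}\,\pi\le h_{\mathbb Z}(\pi)\le h_{\mathbb S_t}(\pi)\le h_{\mathbb S}(\pi)\le \mathrm{TC}(\pi).$$

*Proof.* Let $c_Z$ be the map from $R$ to the cofibre of $R[Z]\to R$. It is zero exactly when $Z$ is split. It is induced by the inclusion of the two poles into the unreduced suspension of $Z$. Unreduced suspension takes joins to smash products, so $c_{Z*Z'}\simeq c_Z\otimes c_{Z'}$. Hence $c_{J_k}\simeq v_R^{\otimes(k+1)}$, which proves the first assertion.

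The last three inequalities follow from (S1), (S2) and (2). For the first, suppose that $J_k$ is $\mathbb Z$-split. The subgroup $\pi\times1$ acts freely on $J_k$. So $H^i(\pi;M)$ is a retract of $H^i(J_k/\pi;M)$, which vanishes for $i>k$. ∎

**Lemma 2.2.** *Let $Z$ be a $G$-CW complex of dimension at most $k$. If every isotropy group of $Z$ fixes an element of $\pi$, then there is a $G$-map $Z\to J_k$.*

*Proof.* For an isotropy group $H$, the fixed set $(J_k)^H$ is the $(k+1)$-fold join of a nonempty set. It is therefore $(k-1)$-connected, and the map can be built one orbit of cells at a time. ∎

**Remark 2.3.** Let $k=h_{\mathbb Z}(\pi)<\infty$. By Lemma 2.1, the projection $EG\times_GJ_k\to BG$ is injective in cohomology with all local coefficients. The following classes pull back to zero, and hence vanish:

- products of $k+1$ zero-divisors, and more generally classes of TC-weight greater than $k$;
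- essential classes of degree greater than $k$;
- classes of degree greater than $k$ that come from Bredon cohomology for the diagonal family, since $\dim J_k=k$.

Also, every subgroup of $G$ acting freely on $\pi$ has cohomological dimension at most $k$, by the proof of Lemma 2.1. Thus $h_{\mathbb Z}$ dominates the lower bounds of [FG, FM, FGLO, GLO2].

## 3. Torus bundles and an upper bound for the height

Fix $d\ge1$ and let $W=\{\pm1\}^d$. Let $B$ be a finite connected aspherical simplicial complex of dimension $m$, with fundamental group $Q$. Suppose given a surjection
$$\rho=(\rho_1,\dots,\rho_d)\colon Q\to W.$$

For $r\ge1$, put $N=rd$ and $\Lambda=(\mathbb Z^r)^d\subset\mathbb R^N$. The group $W$ acts by multiplying the $i$-th block by the $i$-th sign. Define
$$\pi=\Lambda\rtimes Q,\qquad X=\widetilde B\times_Q(\mathbb R^N/\Lambda).$$
Then $X$ is a $K(\pi,1)$ of dimension $N+m$, and it is a closed manifold if $B$ is.

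We also write $\rho$ for the composite $\pi\to Q\to W$. Put $A=\Lambda\times\Lambda$, a normal subgroup of $G$. Since $a\mu a^{-1}=\rho(a)\mu$ for $\mu\in\Lambda$, we have
$$(\lambda,\mu)\in A\text{ fixes }a\in\pi\iff\lambda=\rho(a)\mu. \tag{3}$$

Let $F$ be the $3$-skeleton of the universal cover of $BW=(\mathbb{RP}^\infty)^d$. It is a finite free $W$-complex, homotopy equivalent to a wedge of $3$-spheres. The group $Q$ acts on $F$ through $\rho$.

**Proposition 3.1.** *If $d\ge6$ and $F$ is $R$-split as a $Q$-space, then*
$$h_R(\pi)\le N+6(r+1)+2m.$$

*Proof.* **Step 1: a split skeleton of the cube.** Let $C$ be the $6$-skeleton of $[-1,1]^d$. Let $(w,w')\in W\times W$ act on the cube by coordinatewise multiplication by $ww'$. This gives an action of $G$ through $\rho\times\rho$.

The complex $F\times F$ is a free $(W\times W)$-complex of dimension $6$, and $C$ is $5$-connected. So there is an equivariant map $F\times F\to C$. By (S1)–(S3), $C$ is $R$-split as a $G$-space.

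**Step 2: a complex over the cube.** Let $\Gamma=\mathbb R^r\rtimes\{\pm1\}$, with components $\Gamma_+$ and $\Gamma_-$, each a copy of $\mathbb R^r$. For $1\le i\le d$, define a homomorphism
$$\varphi_i\colon\pi\to\Gamma,\qquad\varphi_i(\lambda,q)=(\lambda_i,\rho_i(q)).$$
Let $G$ act on $\Gamma$ by $(g,h)\gamma=\varphi_i(g)\gamma\varphi_i(h)^{-1}$. If $\varphi_i(g)=(\lambda_i,\delta)$ and $\varphi_i(h)=(\mu_i,\eta)$, this action is
$$(c,\epsilon)\longmapsto(\delta c+\lambda_i-\delta\epsilon\eta\,\mu_i,\ \delta\epsilon\eta). \tag{4}$$
It preserves the barycentric subdivision of the unit cubical tiling of $\Gamma$.

Hence $G$ acts simplicially on the join $E_i=\Gamma_-*\Gamma_+$, possibly exchanging the two ends. This complex is contractible and has dimension $2r+1$. The simplicial map $E_i\to[-1,1]$ sending $\Gamma_\pm$ to $\pm1$ is equivariant. Taking products gives a $G$-map
$$E_1\times\dots\times E_d\to[-1,1]^d.$$

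Let $E$ be the preimage of $C$. The preimage of a closed $j$-dimensional face is a product of $j$ of the joins and $d-j$ copies of $\mathbb R^r$. It is a contractible subcomplex of dimension
$$j(2r+1)+(d-j)r=N+j(r+1).$$
By induction over the faces and the gluing lemma, $E\to C$ is a homotopy equivalence. After barycentric subdivision, $E$ is a $G$-CW complex of dimension $N+6(r+1)$.

**Step 3: isotropy.** Put $Z=\widetilde B\times\widetilde B\times E$, where $G$ acts on the first two factors through $Q\times Q$. The $G$-map $Z\to C$ is a homotopy equivalence, so $Z$ is $R$-split.

The stabilizer of a point of $Z$ lies in $A$, because $Q\times Q$ acts freely on $\widetilde B\times\widetilde B$. For each $i$, the $E_i$-coordinate of the point has positive join weight on some end $\Gamma_{\epsilon_i}$. By (4), an element $(\lambda,\mu)\in A$ translates this end by $\lambda_i-\epsilon_i\mu_i$. So every element of the stabilizer satisfies $\lambda_i=\epsilon_i\mu_i$ for all $i$.

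Choose $a\in\pi$ with $\rho(a)=(\epsilon_1,\dots,\epsilon_d)$. By (3), the stabilizer fixes $a$. Lemma 2.2 now gives a $G$-map $Z\to J_k$ with $k=N+6(r+1)+2m$. The result follows from (S1) and Lemma 2.1. ∎

## 4. A lower bound from K-theory

Keep the notation of Section 3. Let $L_i$ be the real line bundle over $B$ defined by $\rho_i$, and put $\xi=L_1\oplus\dots\oplus L_d$. Let
$$e=\lambda_{-1}(\xi\otimes\mathbb C)=\prod_{i=1}^d\bigl(1-[L_i\otimes\mathbb C]\bigr)\in K^0(B).$$
This Euler class pulls back to zero on any compact space over which the pullback of $\xi$ has a nowhere zero section.

**Proposition 4.1.** *If $r$ is even and $e\ne0$, then $\mathrm{TC}(\pi)\ge2N-m$.*

*Proof.* The subgroup $H=\pi\times\Lambda$ of $G$ contains $A$, and $H/A=Q$. It acts freely on the contractible complex $\widetilde P=\widetilde B\times\mathbb R^N\times\mathbb R^N$ by
$$((\lambda,q),\mu)(b,x,y)=(qb,\ \rho(q)x+\lambda,\ y+\mu).$$
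The quotient is a compact bundle $p\colon P\to B$ with fibre $(\mathbb R/\mathbb Z)^{2N}$. Its structure group acts by signs on the fibre coordinates $x_1,\dots,x_{2N}$.

**Step 1: a nonzero product.** Let $U_j\subset P$ be the open set on which $x_i\ne\frac12$ for all $i>j$. Then $U_{2N}=P$, and $U_0$ is the total space of the vector bundle
$$\nu=\xi^{\oplus r}\oplus\mathbb R^N$$
of rank $2N$ over $B$.

The closed subset $U_j\setminus U_{j-1}$ is a proper retract of $U_j$: replace $x_j$ by $\frac12$. The long exact sequence in compactly supported $K$-theory shows that $K^0_c(U_{j-1})\to K^0_c(U_j)$ is injective. Hence the $K^0(B)$-linear map $K^0_c(U_0)\to K^0(P)$ is injective.

Since $r$ is even, $\nu$ has a complex structure. Let $\theta\in K^0(P)$ be the image of its Thom class. The Thom isomorphism gives
$$\theta\cdot p^*e\ne0. \tag{5}$$
By construction, $\theta$ is pulled back from a reduced class on the Thom space of $\nu$, which is $(2N-1)$-connected.

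**Step 2: a section of $p^*\xi$.** Suppose that $\mathrm{TC}(\pi)=k<2N-m$. By (2), there is an $H$-map $f\colon\widetilde P\to J_k$. Regard $W$ as the vertex set of the cube, and define
$$\beta\colon J_k\to[-1,1]^d,\qquad \beta\Bigl(\sum t_ia_i\Bigr)=\sum t_i\rho(a_i).$$
We have $\beta((g,h)z)=\rho(g)\rho(h)\beta(z)$. So $\beta f$ descends to a section $\sigma$ of $p^*\xi$.

Using the maximum norm, write $P$ as the union of the compact sets
$$P_0=\{\|\sigma\|\le\tfrac12\},\qquad P_1=\{\|\sigma\|\ge\tfrac12\}.$$
The class $p^*e$ restricts to zero on $P_1$.

**Step 3: $\theta$ restricts to zero on $P_0$.** Let $J^s\subset J_k$ be the set of points with nontrivial stabilizer in $A$. It is an $H$-invariant subcomplex.

Suppose that $(\lambda,\mu)\neq0$ fixes $z=\sum t_ia_i$. By (3), $\lambda=\rho(a_i)\mu$ whenever $t_i>0$. In particular some block $\mu_j$ is nonzero. Then the sign $\rho_j(a_i)$ is the same for all $i$ with $t_i>0$, so $\|\beta(z)\|=1$. It follows that $f$ maps the preimage $\widetilde P_0$ of $P_0$ into $J_k\setminus J^s$.

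In the barycentric subdivision of $J_k$, let $J'$ be the subcomplex spanned by the vertices outside $J^s$. Discarding the other barycentric coordinates and renormalizing gives an equivariant retraction $J_k\setminus J^s\to J'$. Together with the projection to $\widetilde B$, we obtain an $H$-map
$$\widetilde P_0\to\widetilde B\times J'.$$

The group $A$ acts freely on $J'$, and $H/A$ acts freely on $\widetilde B$. So $\widetilde B\times J'$ is a free $H$-CW complex of dimension at most $m+k<2N$. It admits an $H$-map to $\widetilde P$, which is a model for $EH$.

By the universal property of $EH$, the composite $\widetilde P_0\to\widetilde B\times J'\to\widetilde P$ is $H$-homotopic to the inclusion. Thus the inclusion $P_0\to P$ factors, up to homotopy, through a CW complex of dimension less than $2N$. Its composite with the map to the Thom space of $\nu$ is therefore null-homotopic, and $\theta|_{P_0}=0$.

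By Steps 2 and 3, the product $\theta\cdot p^*e$ comes from $K^0(P,P_0\cup P_1)=0$. This contradicts (5). ∎

**Remark 4.2.** The same proof works in mod $2$ cohomology, for any $r$, if $w_d(\xi)\ne0$. Taking $d=1$ and $B=S^1$ gives $\mathrm{TC}(K_n)\ge2n-3$ for the $n$-dimensional Klein bottle $K_n$ with fibre $T=T^{n-1}$.

For large $n$ this conflicts with the upper bound of order $3n/2$ stated in [DS, §3]. That bound relies on covering $T\times T$ by motion planning domains invariant under inversion of each factor. On such a domain the two projections satisfy $p_1\simeq p_2$ and $p_1\simeq-p_2$. Both are then null-homotopic, because $H^1(-;\mathbb Z)$ is torsion-free. So such a cover has at least $2n-1$ members, too many to give the stated bound.

## 5. The base, and the proof of Theorem A

We need a base satisfying the hypotheses of both propositions. We use three known results.

- **Anderson–Hodgkin [AH].** If $\Pi$ is a finitely generated abelian group and $i\ge3$, then $\widetilde K^*(K(\Pi,i);\mathbb Z/2)=0$.
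- **The finite Kan–Thurston theorem [BDH, Ma].** Every finite connected complex receives a map from a finite aspherical complex that is an isomorphism on integral homology and is surjective on $\pi_1$.
- **Davis's reflection group trick [Da, Chapter 11].** Every finite aspherical complex is, up to homotopy, a retract of a closed aspherical PL manifold.

**Proposition 5.1.** *For all $d\ge1$ and $t\ge0$ there are a closed aspherical PL manifold $B$ and a surjection $\rho\colon Q=\pi_1B\to W$ such that $F$ is $\mathbb S_t$-split as a $Q$-space and $e\ne0$ in $K^0(B)$.*

*Proof.* Starting from $F/W$, attach cells of dimension at least $t+5$ to kill all homotopy groups in degrees at least $t+4$. Call the result $Y$. Since $W$ is finite, Serre's finite generation theorem lets us use finitely many cells in each dimension.

The inclusion $F/W\subset BW$ extends to a map $c\colon Y\to BW$, which is an isomorphism on $\pi_1$. Its homotopy fibre is $\widetilde Y$. The homotopy groups of $\widetilde Y$ are finitely generated and lie in degrees $3,\dots,t+3$.

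**Step 1: a section over $Y$.** Consider the fibration over $BW$ with fibre $\Omega_1^\infty\mathbb S_t[F]$. Since $F$ is homotopy equivalent to a wedge of $3$-spheres, this fibre has homotopy groups only in degrees $3,\dots,t+3$.

The bundle $F\times_WF\to F/W$ has a diagonal section. Composing with $F\to\Omega_1^\infty\mathbb S_t[F]$ gives a section of our fibration over $F/W$. It extends to a section of the pullback to $Y$, because all remaining cells have dimension at least $t+5$.

**Step 2: the Euler class survives.** A fibration over a CW complex whose fibre has the mod $2$ $K$-theory of a point induces an isomorphism in mod $2$ $K$-theory. This follows by induction over the skeleta of the base and Milnor's exact sequence.

Apply this first to the finite Postnikov tower of $\widetilde Y$, using [AH], and then to $c$. We find that $c$ induces an isomorphism on $K^*(-;\mathbb Z/2)$. By the coefficient exact sequences, it also does so on $K^*(-;\mathbb Z/2^d)$.

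The formula for $e$ defines a class on $BW$. Restrict it along the diagonal map $\mathbb{RP}^{2d}\to(\mathbb{RP}^\infty)^d$. The group $\widetilde K^0(\mathbb{RP}^{2d})$ is cyclic of order $2^d$, generated by $x=1-[L\otimes\mathbb C]$, where $L$ is the tautological line bundle. Moreover $x^2=2x$. The restriction of $e$ is thus $x^d=2^{d-1}x$, which is nonzero modulo $2^d$.

Hence $c^*e$ is nonzero in $K^0(Y;\mathbb Z/2^d)$. The groups $K^i(Y^{(s)};\mathbb Z/2^d)$ are finite, so the $\lim^1$ term in Milnor's sequence vanishes. Therefore $c^*e$ is nonzero on some finite skeleton $Y^{(s)}$, and we may take $s\ge3$.

**Step 3: an aspherical manifold.** Choose a finite Kan–Thurston map $B_0\to Y^{(s)}$. It is an isomorphism in $K$-theory, by the Atiyah–Hirzebruch spectral sequence. Choose a closed aspherical PL manifold $B$ with a homotopy retraction $B\to B_0$. This map is injective in $K$-theory.

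Both maps are surjective on $\pi_1$, so the composite $B\to Y\to BW$ defines a surjection $\rho$. We have $e\ne0$ on $B$ by Step 2. The section from Step 1 pulls back to $B=BQ$, so $F$ is $\mathbb S_t$-split by (S4). ∎

**Proof of Theorem A.** Choose $d\ge6$ with $6/d<\varepsilon$. Take $B$ from Proposition 5.1, and let $m=\dim B$. For each even $r$, Section 3 gives a closed aspherical manifold of dimension $n=rd+m$. By Propositions 3.1 and 4.1,
$$\frac{h_{\mathbb S_t}(\pi)}n\le\frac{rd+6(r+1)+2m}{rd+m},\qquad \frac{\mathrm{TC}(\pi)}n\ge\frac{2rd-m}{rd+m}.$$
The numbers $d$ and $m$ do not depend on $r$. As $r\to\infty$, the right-hand sides tend to $1+6/d$ and $2$ respectively. ∎

## 6. Proof of Theorem C

Assume $h_{\mathbb Z}(\pi)=\mathrm{hd}\,\pi=n$. Since $\mathrm{hd}\le\mathrm{cd}\le h_{\mathbb Z}$, we have $\mathrm{cd}\,\pi=n$. In particular $\pi$ is torsion-free. We may assume $n\ge1$.

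Let $\Phi$ be the normal subgroup of $\pi$ consisting of the elements with finite conjugacy class. A torsion-free group with finite conjugacy classes is abelian [Ne], so $\Phi$ is abelian.

**Step 1: $H_n(\Phi;M)\to H_n(\pi;M)$ is onto for every right $\pi$-module $M$.**

Let $C_i=\mathbb Z[\pi^{i+1}]$ be the standard resolution, with $G$-action
$$(g,h)(a_0,\dots,a_i)=(ga_0h^{-1},\dots,ga_ih^{-1}).$$
Let $C_{\le n}$ be its subcomplex in degrees at most $n$. Listing the vertices of a simplex in the order of the join factors defines an equivariant chain map $C_*(J_n)\to C_{\le n}$.

Let $D_*$ be a free resolution of $\mathbb Z$ over $\mathbb Z\pi$. Since $J_n$ is $\mathbb Z$-split, there is an augmentation-preserving $G$-chain map
$$s\colon D_*\otimes D_*\to C_{\le n}.$$
Fix $x\in D_0$ of augmentation $1$, and put $s_x(y)=s(y\otimes x)$. This is a chain map $D_*\to C_{\le n}$, equivariant for $\pi\times1$.

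Let $R_h$ denote the action of $(1,h)$, so that $R_hs_x=s_{hx}$. Choose $z\in D_1$ with $\partial z=hx-x$. Then $y\mapsto(-1)^{|y|}s(y\otimes z)$ is a $\pi$-equivariant chain homotopy between $s_x$ and $R_hs_x$.

The complex $M\otimes_\pi C_{\le n}$ has no boundaries in degree $n$. So $s_x$ assigns to each $\alpha\in H_n(\pi;M)$ a well-defined cycle $\hat\alpha\in M\otimes_\pi C_n$, and the chain homotopy gives the equality of chains
$$R_h\hat\alpha=\hat\alpha\qquad\text{for all }h\in\pi.$$
This cycle represents $\alpha$, because $D_*\to C_{\le n}\subset C_*$ is a map of free resolutions.

Write $\hat\alpha$ uniquely as a finite sum
$$\hat\alpha=\sum_{(a_1,\dots,a_n)} m_{a_1,\dots,a_n}\otimes(1,a_1,\dots,a_n).$$
We have
$$R_h\bigl(m\otimes(1,a_1,\dots,a_n)\bigr)=mh^{-1}\otimes(1,ha_1h^{-1},\dots,ha_nh^{-1}).$$
So the support of $\hat\alpha$ is a finite subset of $\pi^n$ invariant under simultaneous conjugation. All entries of its tuples therefore lie in $\Phi$. Thus $\hat\alpha$ is a cycle in the standard complex of $\Phi$, which proves Step 1.

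**Step 2: $\Phi\cong\mathbb Z^n$, and it has finite index in $\pi$.**

Choose $M$ with $H_n(\pi;M)\ne0$. Then $H_n(\Phi;M)\neq0$. Homology commutes with directed unions, so $\Phi$ contains a copy of $\mathbb Z^n$.

The normal closure $V$ of this copy in $\pi$ lies in $\Phi$. It is finitely generated, since each generator has finitely many conjugates. As $\mathrm{cd}\,\pi=n$, we get $V\cong\mathbb Z^n$.

There is a free $\mathbb Z\pi$-module $L$ with $H^n(\pi;L)\ne0$ [Br, VIII.2]. By Poincaré duality for $V$, the groups $H^j(V;L)$ vanish for $j\ne n$. Also $H^n(V;L)$ is the module of coinvariants $L_V$ twisted by a sign character, so it is a free $\mathbb Z[\pi/V]$-module. The Lyndon–Hochschild–Serre spectral sequence gives
$$0\ne H^n(\pi;L)=H^n(V;L)^{\pi/V}.$$
A free module over an infinite group has no nonzero invariants. Hence $\pi/V$ is finite, and Step 2 follows.

**Step 3: $\Phi=\pi$.**

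The group $\pi$ is torsion-free and virtually $\mathbb Z^n$, so it is the fundamental group of a closed flat $n$-manifold. Take $M$ to be its orientation module. Then $H_n(\Phi;M)\to H_n(\pi;M)$ is multiplication by $\pm[\pi:\Phi]$ on $\mathbb Z$. It is onto by Step 1, so $\pi=\Phi\cong\mathbb Z^n$.

Finally, let $X$ be a finite aspherical complex with fundamental group $\pi$. Then $\mathrm{hd}\,\pi=\mathrm{cd}\,\pi=\mathrm{cat}(X)$; see [Bi, Theorem 4.6] for the first equality. If $\mathrm{TC}(X)=\mathrm{cat}(X)$, then (1) gives $h_{\mathbb Z}(\pi)=\mathrm{hd}\,\pi$, so $\pi$ is free abelian. ∎

## 7. Proofs of Theorem B and Corollary D

**Proof of Theorem B.** Put $k=h_{\mathbb S}(\pi)$ and $n=\mathrm{cd}\,\pi$. By Lemma 2.1, $n\le k\le\mathrm{TC}(\pi)$, so we may assume that $k$ is finite. If $\pi\cong\mathbb Z^n$, then $\mathrm{TC}(\pi)=n$ and we are done.

Otherwise $\pi$ is nontrivial and torsion-free, so $1\le\mathrm{hd}\,\pi\le n$. We claim that
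$$k\ge2\qquad\text{and}\qquad\mathrm{cd}\,G\le2k-1. \tag{6}$$
Indeed, Theorem C gives $k\ge h_{\mathbb Z}(\pi)\ge\mathrm{hd}\,\pi+1\ge2$. Countable groups satisfy $\mathrm{cd}\le\mathrm{hd}+1$ [Bi, Theorem 4.6]. Therefore
$$\mathrm{cd}\,G\le\mathrm{hd}\,G+1\le2\,\mathrm{hd}\,\pi+1\le2k-1.$$

By (6) and [EG], the space $BG$ has a CW model of dimension at most $\max(3,\mathrm{cd}\,G)\le2k-1$.

Now consider the equivariant map $J_k\to\Omega_1^\infty\mathbb S[J_k]$. After choosing a base point, it is nonequivariantly the stabilization map $J_k\to\Omega^\infty\Sigma^\infty J_k$. Since $J_k$ is $(k-1)$-connected, this map is $(2k-1)$-connected by Freudenthal's theorem.

By Lemma 2.1 and (S4), the fibration over $BG$ with fibre $\Omega_1^\infty\mathbb S[J_k]$ has a section. Since $\dim BG\le2k-1$, obstruction theory lifts this section, up to homotopy, to the bundle with fibre $J_k$. A section of that bundle is a $G$-map $EG\to J_k$. So $\mathrm{TC}(\pi)\le k$ by (2). ∎

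**Remark 7.1.** For a countable group with $\mathrm{cd}\,\pi=n\ge1$, we already have $\mathrm{TC}(\pi)=h_{\mathbb S_t}(\pi)$ for $t\ge n-1$. To see this, put $k=h_{\mathbb S_t}(\pi)\ge n$ and $M=(\Sigma I_{\mathbb S})^{\otimes(k+1)}$. The fibre of $M\to\mathbb S_t\otimes M$ has homotopy only in degrees at least $k+t+2>2n\ge\mathrm{cd}\,G$. So the vanishing of $v_{\mathbb S_t}^{\otimes(k+1)}$ implies that of $v_{\mathbb S}^{\otimes(k+1)}$. Thus finitely many stable stems suffice in each dimension, while by Theorem A no fixed number suffices in all dimensions.

**Proof of Corollary D(1).** The inequality $\le$ is the usual product inequality. For the converse, put $\pi'=\pi\times\mathbb Z$ and $G'=\pi'\times\pi'$. Let $v$ and $v'$ be the canonical classes of $\pi$ and $\pi'$ over $\mathbb S$.

The module $\mathbb S[\pi']$ is induced from the diagonal subgroup of $G'$. So a map of $\mathbb S[G']$-modules out of $\mathbb S$ factors through $v'$ exactly when its restriction to the diagonal is zero. This holds for the pullback of $v$. It also holds for the class $z\colon\mathbb S\to\Sigma\mathbb S$ obtained by pulling back the generator of the reduced stable cohomotopy of $S^1=B\mathbb Z$ along
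$$G'\to\mathbb Z,\qquad((g,i),(h,j))\mapsto i-j.$$
Hence $v^{\otimes k}\otimes z$ factors through $(v')^{\otimes(k+1)}$.

Restrict to $G\times\mathbb Z\times\{0\}$, whose classifying space is $BG\times S^1$. External multiplication by $z$ is split injective, because the top cell of $S^1_+$ splits off stably. So $v^{\otimes k}\ne0$ implies $(v')^{\otimes(k+1)}\ne0$. Now apply Theorem B. ∎

**Proof of Corollary D(2).** We use two results of Dranishnikov [D1]. First, the monoidal topological complexity of $X$ is at most $k$ if and only if the $(k+1)$-fold fibrewise join of the path fibration has a section that agrees over the diagonal with the constant-path section. By homotopy extension, agreement up to fibrewise homotopy suffices, so this condition is homotopy invariant. Second, the conjecture holds for connected Lie groups, and hence for complexes homotopy equivalent to tori.

Let $X$ be any other finite aspherical complex, with fundamental group $\pi$. By Theorem C, $k=\mathrm{TC}(X)>\mathrm{cd}\,\pi\ge1$. The fibrewise join has a section, and its fibre is equivalent to $J_k$. The obstructions to deforming this section over the diagonal to the constant-path section lie in $H^i(\pi;\pi_i(J_k))$. These groups vanish for $i<k$ by connectivity, and for $i\ge k$ because $k>\mathrm{cd}\,\pi$. ∎
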